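# Stability of Integrals in Two Dimensions under Perturbations of Optimal Smoothness

Claude

*Autonomous unpublished manuscript*

## 1. Background and Statement of Results

Let $S(x,y)$ be a smooth real-valued function near the origin of $\mathbb R^2$, with $S(0,0)=0$. For a neighborhood $U$ of the origin, put
$$M_{S,U}(\epsilon)=|\{(x,y)\in U:|S(x,y)|<\epsilon\}|.$$
If the Taylor series of $S$ is not zero and $U$ is small, then by [V] and [G1] there is a best estimate of the form
$$M_{S,U}(\epsilon)=O(\epsilon^j|\ln\epsilon|^p)\quad\text{as }\epsilon\to0,\qquad j>0,\quad p\in\{0,1\}.\tag{1.1}$$
Its exponents $j$ and $p$ are called the *growth index* of $S$ and its *multiplicity*. The stability problem asks whether (1.1) persists, with a fixed neighborhood and a fixed constant, when $S$ is perturbed. Varchenko [V] showed that the answer is negative in three dimensions. In two dimensions Karpushkin settled the analytic case.

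**Theorem** ([K2]). *Let $S$ be real-analytic with a critical point at the origin, of growth index $j$ and multiplicity $p$. There are a disk $D$ centered at the origin and $\delta,C>0$ such that $M_{S+f,D}(\epsilon)\le C\epsilon^j|\ln\epsilon|^p$ for $0<\epsilon<\frac12$, whenever $f$ is real on $D$ and has a holomorphic extension bounded by $\delta$ to the corresponding complex ball.*

Phong, Stein and Sturm [PSSt] proved a slightly weaker statement by another method. For smooth $S$ and $f$, Greenblatt [G2, Theorem 1.1] obtained this bound for $S+tf$ when finitely many derivatives of $f$ at the origin are small. In his theorem the disk depends on $S+tf$, the number of derivatives is unspecified, and finitely many $t\in(-1,1)$ are excluded. He left open whether this exclusion is necessary.

In this paper we prove the full smooth analogue of Karpushkin's theorem, for both sublevel sets and oscillatory integrals. We also find exactly how many derivatives of the perturbation must be controlled, as a function of $j$. At a regular point or a Morse critical point the uniform estimates are classical. Every other critical point has growth index less than 1 by [G1], so we assume throughout that $0<j<1$.

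**Definition 1.1.** Given $0<j<1$, let
$$h=\frac1j,\qquad k=\lfloor h\rfloor+1,\qquad \nu=\frac{hk}{k-h},\qquad N=N(j)=\lfloor\nu\rfloor .$$

Thus $\frac1k+\frac1\nu=j$, and $N$ is the largest integer with $\frac1k+\frac1N\ge j$. Since $h\ge k-1$, we have $N\ge k(k-1)\ge k\geq 2$. If $h$ is an integer, then $N=h(h+1)$.

**Theorem 1.1.** *Let $0<j<1$ and $p\in\{0,1\}$. Suppose $S$ is smooth, $S(0,0)=0$, and (1.1) holds for some neighborhood $U$ of the origin. For each sufficiently small disk $D$ centered at the origin there are $\delta,C>0$ such that every real-valued $f$ with $\|f\|_{C^N(\bar D)}\le\delta$ satisfies*
$$M_{S+f,D}(\epsilon)\le C\epsilon^j|\ln\epsilon|^p,\qquad 0<\epsilon<\tfrac12.\tag{1.2}$$

In particular, $j$ and $p$ can be taken to be the growth index and multiplicity of $S$. The number of derivatives cannot be lowered for any $j$.

**Theorem 1.2.** *For every $0<j<1$, $p\in\{0,1\}$ and real $0\le s<N(j)$, Theorem 1.1 is false with the $C^s$ norm in place of the $C^N$ norm, even for $f\in C^\infty$.*

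**Proof.** Let $S=y^k+x^N$. The set $\{|S|<1\}\subset\mathbb R^2$ has finite area. Indeed, it is a disk if $k=N=2$. Otherwise $N(k-1)/k>1$, and its vertical sections have length $O((1+|x|)^{-N(k-1)/k})$. Scaling gives $M_{S,U}(\epsilon)=O(\epsilon^{1/k+1/N})$, so (1.1) holds.

Let $f=-x^N\chi(x/r)$, where $\chi$ is a cutoff equal to 1 near 0. Then $\|f\|_{C^s}=O(r^{N-s})$ as $r\to0$. But $S+f=y^k$ near the origin, and this function has growth index $\frac1k<j$. ∎

Theorem 1.2 concerns the class of all $S$ satisfying (1.1). A particular $S$ may need fewer derivatives, and we do not determine the least number for each individual $S$.

Our first corollary answers the question of [G2]: no values of $t$ need be excluded.

**Corollary 1.3.** *For $S$ as in Theorem 1.1 there are $\delta',C>0$ with the following property. If $f$ is $C^N$ near the origin and its derivatives of order at most $N$ at the origin are bounded by $\delta'$, then there is a disk $D_f$ centered at the origin such that $M_{S+tf,D_f}(\epsilon)\le C\epsilon^j|\ln\epsilon|^p$ for all $|t|\le1$ and $0<\epsilon<\frac12$.*

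**Proof.** Let $f_0$ be the Taylor polynomial of $f$ of degree $N$, and let $\chi$ be a cutoff equal to 1 near the origin. By Taylor's theorem, $\chi(x/r,y/r)(f-f_0)\to0$ in $C^N$ as $r\to0$. So if $\delta'$ and then $r$ are small, Theorem 1.1 applies to $t\,[f_0+\chi(x/r,y/r)(f-f_0)]$. This function equals $tf$ near the origin. ∎

**Corollary 1.4.** *In the setting of Theorem 1.1, if $0<s<j$, then $f\mapsto\int_D|S+f|^{-s}$ is finite and continuous on the ball $\|f\|_{C^N(\bar D)}\le\delta$.*

**Proof.** By (1.2), the zero set of $S+f$ is null and the integrands are bounded in $L^q(D)$ for $1<q<j/s$. Now apply Vitali's convergence theorem. ∎

We next describe the proof of Theorem 1.1. A truncated form of Varchenko's algorithm [V] reduces the problem to certain weighted homogeneous polynomials $P$, which we call models. A suitably normalized perturbation of $P$ has a natural scale. On weighted annuli above this scale it is close to $P$, and Van der Corput's lemma applies as in [IKeM] and [IM]. At this scale it is close to a nontrivial deformation of $P$ by terms of lower weight, which is treated by induction. This use of weighted dilations goes back to Duistermaat [D] and Karpushkin [K1].

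The main new step is Lemma 4.2. It shows that each singularity of such a deformation reduces to a strictly simpler model for the same $j$ and $p$. Since $j$ stays fixed and all coordinate changes are polynomial, the induction loses no derivatives. Karpushkin's theorems are not used.

**Oscillatory Integrals.**

Let
$$J_{S,\phi}(\lambda)=\int_{\mathbb R^2}e^{i\lambda S(x,y)}\phi(x,y)\,dx\,dy.$$
Karpushkin [K1] proved the bound $|J_{S+f,\phi}(\lambda)|\le C_\phi\lambda^{-j}(\ln\lambda)^p$ for analytic $S$, uniformly in small analytic $f$. For smooth functions it has been known in the following cases.

- It holds for special singularities: those with $j>\frac12$ [D], certain isolated ones with $j=\frac12$ [CV], those of type $D_\infty$ [IS], and quartic ones [RSK].
- It holds for all $S$ of finite type when $f$ is linear [IKeM], [IM].
- Greenblatt [G3, Theorem 2.2] proved it when $f$ is a "good direction", which means roughly that $f$ has no terms below the principal face of the Newton polygon of $S$. He left open the case of a smooth $S$ whose principal face is unbounded.

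The next theorem has none of these restrictions. Here $C^j$ is the Hölder space of exponent $j$.

**Theorem 1.5.** *Let $S,j,p$ be as in Theorem 1.1. For each sufficiently small disk $D$ centered at the origin there are $\delta,C>0$ such that*
$$|J_{S+f,\phi}(\lambda)|\le C\|\phi\|_{C^j}\lambda^{-j}(\ln\lambda)^p$$
*whenever $\lambda\ge2$, $f$ is real-valued with $\|f\|_{C^N(\bar D)}\le\delta$, and $\phi$ is supported in $D$.*

Both norms are optimal. For $f$ this follows from the example in Theorem 1.2, since the phase $y^k$ gives decay of exact order $\lambda^{-1/k}$. For $\phi$, take $\phi=e^{-i\lambda S}\chi$ with $\int\chi=1$. Then $J_{S,\phi}(\lambda)=1$ and $\|\phi\|_{C^s}=O(\lambda^s)$, so no exponent $s<j$ suffices.

## 2. Lemmas about stability and one-dimensional Van der Corput lemmas

From now on $j$, $p$, and the numbers of Definition 1.1 are fixed. The *order* of a function at a point is the least $l\ge1$ such that some derivative of order $l$ is nonzero there. The value of the function plays no role in this definition.

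We treat sublevel sets and oscillatory integrals together, using test functions as in Kosov [Ko]. Let $\mathcal G$ be the class of Borel functions $G:\mathbb R\to\mathbb C$ such that $|G|\le1$ and $|\int_a^bG|\le2$ for all $a<b$. It is translation invariant, and it contains $e^{it}$ and the indicator function of $(-1,1)$.

**Definition 2.1.** Let $0<s\le1$ and $q\in\{0,1\}$. A smooth function $T$ is *$(s,q)$-stable at* $z$ if there are a neighborhood $U$ of $z$ and $\delta,C>0$ such that
$$\Big|\int G(\lambda F)\,\phi\,dx\,dy\Big|\le C\|\phi\|_{C^s}\lambda^{-s}(\ln(2+\lambda))^q\tag{2.1}$$
for all $F=T+f$ with $\|f\|_{C^N(\mathbb R^2)}\le\delta$, all $G\in\mathcal G$, all $\lambda>0$, and all $\phi$ supported in $U$. We say *stable* for $(j,p)$-stable.

We will use three properties of this notion.

- **(S1)** It is preserved by smooth coordinate changes, by adding a constant to $T$, and by multiplying $T$ by a positive constant.
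- **(S2)** If $T$ is stable at $z$ and $V$ is a neighborhood of $z$, then every smooth function close enough to $T$ in $C^N(V)$ is stable at $z$.
- **(S3)** Let $K$ be a compact subset of a bounded open set $V$. Let $\mathcal F$ be a compact set of polynomials of bounded degree, each $(s,q)$-stable at every point of $K$. Then there are $\delta,C>0$ such that (2.1) holds whenever $F$ is within $\delta$ of $\mathcal F$ in $C^N(V)$ and $\phi$ is supported in $K$.

These follow from the definition after multiplying perturbations by a fixed cutoff. For (S3) one also uses a partition of unity on $K$ and a finite cover of $\mathcal F$.

We recall the sublevel form of Van der Corput's lemma (see [CaCWr]). If $l\ge1$, $g\in C^l(I)$ and $|g^{(l)}|\ge c>0$ on an interval $I$, then
$$|\{t\in I:|g(t)|\le\sigma\}|\le C_l(\sigma/c)^{1/l}.\tag{2.2}$$

We need two more elementary estimates. First, suppose $g\in C^2$ and $g'\ne0$ on an interval $J$. Integrating by parts with a bounded primitive of $G$ gives
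$$\Big|\int_JG(\lambda g)\Big|\le\frac4\lambda\Big(\sup_J\frac1{|g'|}+\operatorname{Var}_J\frac1{g'}\Big).\tag{2.3}$$
Second, suppose $|u|\le1$ and the integral of $u$ over each subinterval of $J$ has modulus at most $\eta$. Then for $0<s\le1$,
$$\Big|\int_Ju\phi\Big|\le(\eta+2|J|\eta^s)\|\phi\|_{C^s}.\tag{2.4}$$
To see this, assume $\|\phi\|_{C^s}=1$, extend $\phi$ by constants outside $J$, and let $\tilde\phi(t)$ be its mean over $[t,t+\eta]$. Then $|\phi-\tilde\phi|\le\eta^s$ and $|\tilde\phi'|\le\eta^{s-1}$, and one integrates $\int_Ju\tilde\phi$ by parts.

**Lemma 2.2.** *Suppose $l\ge2$, $g\in C^l(I)$, and $|g^{(l)}|\ge c>0$ and $|g'|\le B$ on $I$. If $0<s<\frac1{l-1}$, then for all $\sigma,\lambda>0$ and $G\in\mathcal G$,*
$$\Big|\int_IG(\lambda g)\phi\Big|\le C_{l,c,B,s}\|\phi\|_{C^s}\Big(|\{t\in I:|g'(t)|<\sigma\}|+\frac1{\lambda\sigma}+\lambda^{-s}\Big).$$

**Proof.** The first term accounts for the set where $|g'|<\sigma$. Let $\sigma_i=2^i\sigma$ for $i\ge0$. By Rolle's theorem $g''$ has at most $l-2$ zeroes. Hence $\{\sigma_i\le|g'|<2\sigma_i\}$ consists of at most $2l$ intervals on which $g'$ is monotone. By (2.2), each has length $O(\sigma_i^{1/(l-1)})$. By (2.3) and (2.4), each contributes at most
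$$C\|\phi\|_{C^s}\big((\lambda\sigma_i)^{-1}+\lambda^{-s}\sigma_i^{\frac1{l-1}-s}\big).$$
Now sum over those $i$ with $\sigma_i\le B$. ∎

**Lemma 2.3.** *If $T$ has order $l\le N$ at $z$, then $T$ is $(s,0)$-stable at $z$ for all $0<s\le\frac1l$. In particular, $T$ is stable at $z$ if $l\le h$.*

**Proof.** After a rotation, $|\partial_y^lF|\ge c>0$ on a small square about $z$, provided $\delta$ is small. The estimate is trivial for $\lambda\le1$, so let $\lambda>1$ and integrate first in $y$. If $l=1$, use (2.3), (2.4), and $N\ge2$. If $l\ge2$, use Lemma 2.2 with $\sigma=\lambda^{-(l-1)/l}$, together with (2.2). ∎

The next lemma is what allows us to use $\lfloor\nu\rfloor$ derivatives rather than $\lceil\nu\rceil$.

**Lemma 2.4.** *Suppose $N<mk\le\nu$ and*
$$P=c_ky^k+\sum_{b=1}^{k-2}c_bx^{m(k-b)}y^b$$
*is a polynomial in which $c_k$ and at least one other coefficient are nonzero. Then $P$ is stable at the origin.*

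**Proof.** Here $k\ge3$. Since $\nu\geq mk>N\ge k(k-1)$, we have $m>k-1$ and $j=\frac1k+\frac1\nu<\frac1{k-1}$. Fix $b\le k-2$ with $c_b\ne0$. The integer $a=m(k-b)$ satisfies $a\le mk-m<N+1-(k-1)$, so $a\le N-k+1$.

We work on $[-1,1]^2$, with $F=P+f$, $\delta$ small, and $\lambda\ge1$. Then $|\partial_y^kF|$ is bounded above and below. The function $\partial_y^{k-1}F=k!\,c_ky+\partial_y^{k-1}f$ vanishes on a graph $y=\psi(x)$ with $\|\psi\|_{C^{N-k+1}}=O(\delta)$. Put
$$u_i(x)=\partial_y^iF(x,\psi(x)),\qquad\rho(x)=\max_{1\le i\le k-2}|u_i(x)|^{1/(k-i)}.$$
We have $u_b=b!\,c_bx^a+O(\delta)$ in $C^{N-k+1}$, so $|u_b^{(a)}|$ is bounded below. By (2.2),
$$|\{x:\rho(x)\le t\}|\le Ct^{(k-b)/a}=Ct^{1/m}.\tag{2.5}$$

Fix $x$ with $\rho=\rho(x)>0$, and let $g(y)=F(x,y)$. We claim that
$$|\{y:|g'(y)|<\sigma\}|\le C(\sigma/\rho)^{1/(k-2)}\qquad(\sigma>0).\tag{2.6}$$
Choose $i$ with $|u_i|=\rho^{k-i}$. By Taylor's formula about $\psi(x)$, there is a constant $\theta>0$ such that $|g^{(i)}|\ge\frac12\rho^{k-i}$ on the interval $J=\{y\in[-1,1]:|y-\psi(x)|\le\theta\rho\}$. Outside $J$ we have $|g^{(k-1)}|\ge c\rho$, and there (2.2) gives the bound in (2.6).

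On $J$, if $\sigma\ge\frac12\rho^{k-1}$, the bound $|J|\le2\theta\rho$ suffices. If $\sigma<\frac12\rho^{k-1}$, the part of the set lying in $J$ is empty when $i=1$. When $i\ge2$, its measure is at most
$$C\rho\,(\sigma/\rho^{k-1})^{1/(i-1)}\le C\rho\,(\sigma/\rho^{k-1})^{1/(k-2)}=C(\sigma/\rho)^{1/(k-2)}.$$
This proves (2.6).

Apply Lemma 2.2 with $l=k$ and $s=j$. We may take $\sigma=\lambda^{-(k-1)/k}$ and use (2.2), or take $\sigma=\lambda^{-1}(\lambda\rho)^{1/(k-1)}$ and use (2.6). So the $y$-integral is at most
$$C\|\phi\|_{C^j}\Big(\lambda^{-j}+\lambda^{-1/k}\min\big(1,(\lambda^{1/k}\rho(x))^{-1/(k-1)}\big)\Big).$$
By (2.5) and $m>k-1$, the integral in $x$ of the second term in parentheses is at most
$$C\lambda^{-1/k}\sum_{n\ge0}2^{-n/(k-1)}(2^n\lambda^{-1/k})^{1/m}\le C\lambda^{-\frac1k-\frac1{mk}}\le C\lambda^{-j}.\qquad∎$$

## 3. The algorithm reducing a function to a model

For $m\ge1$, the *$m$-degree* of $x^ay^b$ is $a+mb$. Let $T$ be smooth, with $T(0,0)=0$ and nonzero Taylor series at the origin. Write $v_m(T)$ for the least $m$-degree of a term of this series. The *$m$-initial form* of $T$ is the sum of the terms of that degree. We use three standard facts.

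- **(F1)** If $m<m'$, each exponent of $y$ in the $m$-initial form is at least each exponent of $y$ in the $m'$-initial form. This is the convexity of the Newton polygon.
- **(F2)** If $\psi(x)=cx^l+O(x^{l+1})$, the substitution $y\mapsto y+\psi(x)$ preserves $v_m$ for $m\le l$. It changes the $l$-initial form $P(x,y)$ into $P(x,y+cx^l)$.
- **(F3)** If $\alpha=v_m(T)$, then as $r\to0$ the functions $r^{-\alpha}T(rx,r^my)$ converge to the $m$-initial form, in $C^N$ on bounded sets. Hence, by (S1) and (S2), $T$ is stable at the origin if this form is.

Let $P$ be a real polynomial whose terms all have $m$-degree $\alpha$, and suppose $\deg_yP\ge k$. To the pair $(P,m)$ we attach the numbers
$$\xi=\alpha-hm,\qquad\mu=\text{the largest order of $P$ at a point of }\mathbb R^2\setminus\{0\}.$$
Thus $(\xi,h)$ lies on the line $a+mb=\alpha$, and $\xi\le h$ is equivalent to $j\alpha\le1+m$.

Let $x^{a_1}y^{b_1}$ be the monomial of $P$ with the largest power of $y$. If $\xi\le h$, then $km\le a_1+mb_1=\alpha\le h(1+m)$. Therefore
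$$m\le\frac h{k-h},\qquad\alpha\le\nu,\qquad a_1<h<b_1\le\frac\alpha m\le2h.\tag{3.1}$$
Moreover,
$$\text{if }\xi\le h\le\mu,\text{ then $P(1,y)$ or $P(-1,y)$ has a real root of multiplicity at least }\mu.\tag{3.2}$$
Indeed, at a point of order $\mu>1$ the gradient of $P$ vanishes, and so does $P$ by Euler's identity. The point is not on the $y$-axis, since there $\partial_x^{a_1}P\ne0$ and $a_1<\mu$. A dilation therefore moves it to a line $x=\pm1$.

**Definition 3.1.** Such a pair $(P,m)$ is a *model* if $\xi\le h$ and $\mu\le h$, and if in addition at least one of these inequalities is strict when $p=0$.

The least exponent of $y$ in a model is at most $\mu$, as one sees at the point $(1,0)$. So a model has at least two terms. Two terms determine $m$ and $\alpha$, and their exponents are at most $\nu$ by (3.1). Hence **only finitely many pairs $(\xi,m)$ occur among models**. The same holds among all $(P,m)$ with $\xi\le h$ and at least two terms.

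**Definition 3.2.** A *frame* for $T$ is a pair $(\Phi,m)$ such that the $m$-initial form $P$ of $T\circ\Phi$ has $\deg_yP\ge k$. Here either $m=1$ and $\Phi$ is a rotation, or $m>1$ and $\Phi$ has one of the forms
$$\Phi(x,y)=(x,\,y+\psi(x)),\qquad\psi(0)=0,\tag{3.3a}$$
$$\Phi(x,y)=(y+\psi(x),\,x),\qquad\psi(0)=\psi'(0)=0,\tag{3.3b}$$
with $\psi$ a real polynomial. The numbers $\alpha,\xi,\mu$ of the frame are those of $(P,m)$.

**Lemma 3.3.** *Suppose $T$ has finite order at least $k$ at the origin, and every frame for $T$ has $\xi\le h$. Then some frame has $\mu\le h$.*

**Proof.** A suitable rotation gives a frame with $m=1$. If it has $\mu\le h$, we are done. Otherwise $\mu\ge k$, and by (3.2) the 1-initial form of $T$ has a real linear factor of multiplicity at least $k$. Taking $\Phi=(x,y+cx)$ or $\Phi=(y,x)$ and $m=1$, we reach the following situation:

$(*)$ $\Phi$ has the form (3.3a) or (3.3b), and $y^k$ divides the $m$-initial form of $T\circ\Phi$.

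Assume $(*)$, and let $x^ay^b$ be the monomial of this initial form with least $b$. Then $(a,b)$ is a vertex of the Newton polygon of $T\circ\Phi$, and $b\ge k$. It is not the lowest vertex, since otherwise $(\Phi,m')$ would be a frame for all $m'>m$, contrary to (3.1). So it is the upper endpoint of a compact edge, of slope $-1/m'$ with $m'>m$. Then $(\Phi,m')$ is a frame, and its initial form $P'$ has at least two terms.

If this frame has $\mu\le h$, we are done. Otherwise, by (3.2), one of $P'(\pm1,y)$ has a real root $y_0$ of multiplicity at least $k$. If $y_0=0$, then $(*)$ holds with $m'$ in place of $m$.

Suppose $y_0\ne0$, and let $q$ be the denominator of $m'$. The exponents of $y$ in $P'$ are congruent modulo $q$. So multiplying $y_0$ by the $q$th roots of unity gives $q$ roots of the same multiplicity. Since $\deg_yP'\le2h<2k$, we get $q=1$. Thus $m'\ge2$ is an integer, and $(y-cx^{m'})^k$ divides $P'$ for some real $c$. After adding $cx^{m'}$ to $\psi$, we again have $(*)$ with $m'$ in place of $m$, by (F2).

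The successive values of $m'$ increase and lie in a finite set, so the process stops. ∎

**Theorem 3.4.** *Let $S$ be as in Theorem 1.1. Then either $S$ has order at most $h$ at the origin, or $S$ has a frame for which $(P,m)$ is a model.*

**Proof.** The Taylor series of $S$ is nonzero, since otherwise $M_{S,U}(\epsilon)\ge c_n\epsilon^{2/n}$ for every $n$ and small $\epsilon$. Suppose the order of $S$ is at least $k$. For any frame, $\Phi$ preserves area, so (F3) and Fatou's lemma give
$$\liminf_{r\to0}\,r^{-1-m}M_{S,U}(r^\alpha)\ge|\{z\in\mathbb R^2:|P(z)|<1\}|>0.\tag{3.4}$$
Comparing with (1.1), we find $j\alpha\le1+m$, that is, $\xi\le h$. Lemma 3.3 now gives a frame with $\mu\le h$.

Suppose $p=0$ and this frame has $\xi=\mu=h$. Then the left side of (3.4) is finite by (1.1). On the other hand, by (3.2) there are a sign and a real $y_0$ such that
$$|P(\pm x,x^mt)|\le Cx^\alpha|t-y_0|^h\qquad(x\ge1,\ |t-y_0|\le1).$$
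The corresponding vertical sections of $\{|P|<1\}$ have length at least $cx^{m-\alpha/h}=c/x$. So this set has infinite area, contradicting (3.4). ∎

## 4. Deformations of a model; preliminary lemmas

Our first lemma compares the behavior of a polynomial at the origin with its behavior at infinity. Like the method of [PSSt], it uses symmetric functions of differences of roots. The particular functions used are semi-invariants in the sense of classical invariant theory.

**Lemma 4.1.** *Let $Q$ be a real polynomial of degree $n\ge1$ in $y$, all of whose terms have $m$-degree at most $\alpha$. Suppose $2\beta$ is an integer, $\frac n2\le\beta\le n$, and each root of $Q$ in an algebraic closure of $\mathbb R(x)$ has multiplicity at most $\beta$. If $\psi$ is a polynomial and all terms of $Q(x,y+\psi(x))$ have $m'$-degree at least $\alpha'$, then*
$$\alpha'-m'\beta\le\alpha-m\beta.$$

**Proof.** Replacing $Q$ by $Q^2$ doubles $n,\alpha,\alpha',\beta$, so we may assume $\beta$ is an integer. For a general polynomial $\sum_{b\le n}c_by^b=c_n\prod_{i=1}^n(y-r_i)$ and an integer $d\ge1$, let
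$$\Delta_d=c_n^d\sum_{\sigma\in\mathfrak S_n}\ \prod_{i=1}^{n-\beta}\big(r_{\sigma(i)}-r_{\sigma(i+\beta)}\big)^d.$$
The pairs $\{i,i+\beta\}$ are disjoint because $n-\beta\le\beta$. So the sum is a symmetric polynomial of degree at most $d$ in each root. It is therefore a polynomial of degree at most $d$ in the elementary symmetric functions $\pm c_b/c_n$. It is also homogeneous of degree $d(n-\beta)$ in the roots. It follows that $\Delta_d$ is a linear combination of products
$$c_{e_1}\cdots c_{e_d},\qquad e_1+\cdots+e_d=d\beta.\tag{4.1}$$
Also, $\Delta_d$ is unchanged by translations in $y$.

Now take $c_b=c_b(x)$ to be the coefficients of $Q$, so that $\Delta_d\in\mathbb R[x]$. If the roots are listed with equal ones consecutive, then $r_i\ne r_{i+\beta}$ for all $i$. Thus the products $\prod_i(r_{\sigma(i)}-r_{\sigma(i+\beta)})$ are not all zero. By Newton's identities their power sums are not all zero, so we can fix $d$ with $\Delta_d\ne0$.

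Since $\deg c_b\le\alpha-mb$, (4.1) gives $\deg\Delta_d\le d(\alpha-m\beta)$. We may also compute $\Delta_d$ from $Q(x,y+\psi(x))$, in which the coefficient of $y^b$ vanishes to order at least $\alpha'-m'b$ at $x=0$. Hence $\Delta_d$ vanishes there to order at least $d(\alpha'-m'\beta)$. This cannot exceed its degree. ∎

For the rest of this section, fix a model $(P,m)$ with numbers $\alpha,\xi,\mu$. Let $W$ be the real span of the monomials $x^ay^b$ with $0<a+mb<\alpha$. Let $\Gamma$ be the group of area-preserving maps
$$\gamma_\tau(x,y)=\Big(x+\tau_*,\ y+\sum_{0\le i<m}\tau_ix^i\Big),\qquad\tau=(\tau_*,\tau_0,\tau_1,\dots).$$
It contains the translations, and it preserves $P+W$ up to additive constants. Call $Q\in P+W$ *nontrivial* if $Q\circ\gamma-P$ is nonconstant for every $\gamma\in\Gamma$.

**Lemma 4.2.** *Let $Q\in P+W$ be nontrivial, and let $(\Phi,m')$ be a frame for $Q$, with numbers $\alpha'$ and $\xi'=\alpha'-hm'$. Then $\xi'\le\xi$. Equality is possible only if $m'>m$ and $\mu=h$.*

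**Proof.** When $\Phi$ has the form (3.3a) or (3.3b), write $\psi=cx^l+\cdots$ with $c\neq0$, and put $l=\infty$ if $\psi=0$. We begin with an observation.

$(\dagger)$ Let $Q^*$ be a polynomial such that the $m'$-initial form of $Q^*(x,y+\psi(x))$ has degree at least $k$ in $y$. If $2\le l<m'$, then $\deg_xQ^*\ge2k$.

Indeed, by (F1), $y^k$ divides the $l$-initial form of $Q^*(x,y+\psi(x))$. So by (F2), $(y-cx^l)^k$ divides the $l$-initial form of $Q^*$.

Suppose first that $\Phi$ has the form (3.3b), so that $l\ge2$. Let $Q^*(x,y)=Q(y,x)$. Then $\deg_xQ^*\le\alpha/m\le2h<2k$, and $(\dagger)$ forces $l\ge m'$. By (F2), $\alpha'=v_{m'}(Q^*)\le m'a_1+b_1$. Using (3.1) and $m'>1$, we get
$$\xi'\le m'(a_1-h)+b_1<a_1+(b_1-h)\le a_1+m(b_1-h)=\xi.$$

Next suppose that $\Phi$ has the form (3.3a). Write $\psi=\psi_0+\psi_1+\psi_2$, separating the terms of degree less than, equal to, and greater than $m$. Replace $Q$ by $Q(x,y+\psi_0+\psi_1)$, $P$ by $P(x,y+\psi_1)$, and $\psi$ by $\psi_2$. This leaves $Q\circ\Phi$ unchanged, and the new $(P,m)$ is a model with the same $\alpha,\xi,\mu$. We still have $Q\in P+W$, and $Q\ne P$ by nontriviality. Now $l>m$, and there are two cases.

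*Case 1: $l\ge m'$.* Here $\alpha'=v_{m'}(Q)$ by (F2). This equality also holds when $\Phi$ is a rotation and $m'=1$, so the present case covers those frames too. Each monomial $x^ay^b$ of $P$ occurs in $Q$. Therefore $\alpha'\le a+m'b$, which says that
$$\xi'\le\xi+(m'-m)(b-h).$$
If $m'<m$, take $b=b_1>h$ to get $\xi'<\xi$. If $m'>m$, take the least $b$, which satisfies $b\le\mu\le h$. This gives $\xi'\le\xi$, with equality only if $\mu=h$. If $m'=m$, any term of $Q-P$ shows that $\alpha'<\alpha$, so $\xi'<\xi$.

*Case 2: $m<l<m'$.* Here $l\ge2$. If $m=1$, then $\deg_xQ\le\alpha\le2h$, contrary to $(\dagger)$. So $m>1$, and $n=\deg_yQ$ satisfies $k\le n\le\alpha/m<2h$. Let $\beta=\max(\frac n2,\mu)$. Then $\beta\le h<n$, and $\beta=h$ only if $\mu=h$.

We check the hypothesis of Lemma 4.1 on multiplicities. A root of $Q$ of multiplicity $e>\frac n2$ has no other conjugate over $\mathbb R(x)$, so it lies in $\mathbb R(x)$. By Gauss's lemma, $L^e$ divides $Q$ for some real polynomial $L(x,y)$ of degree one in $y$. Let $L_0$ be the part of $L$ of highest $m$-degree. Then $L_0^e$ divides $P$. Now $L_0$ is either divisible by $x$ or of the form $c'y+c''x^m$ with $c'\ne0$. In both cases it has a real zero other than the origin. Hence $e\le\mu\le\beta$.

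Lemma 4.1 therefore gives $\xi'\le\xi+(m'-m)(\beta-h)$, which proves the assertion. ∎

The last lemma of this section removes the trivial deformations. For a function $F$, let $\mathcal LF\in W$ be the sum of its Taylor terms at the origin with $0<a+mb<\alpha$, and write
$$F_r(x,y)=r^{-\alpha}F(rx,r^my).$$

**Lemma 4.3.** *Suppose $\alpha\le N$. There is a subspace $W_0\subset W$, spanned by monomials, with the following properties.*

**a)** *If $R\in W_0$ and $R\ne0$, then $P+R$ is nontrivial.*

**b)** *If $\delta$ is small and $F=P+f$ with $\|f\|_{C^N(\mathbb R^2)}\le\delta$, then $\mathcal L(F\circ\gamma_\tau)\in W_0$ for some $|\tau|\le C\delta$.*

**Proof.** The polynomials $\partial_xP$ and $x^i\partial_yP$ ($0\le i<m$) lie in $W$. We claim they are linearly independent. Since $\partial_yP\ne0$, a relation among them would have the form $\partial_xP+\theta'(x)\partial_yP=0$, with $\theta$ a polynomial and $\theta(0)=0$. Then $P(x,y)=P(0,y-\theta(x))=c(y-\theta(x))^{b_1}$, contradicting $\mu\le h<b_1$.

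Let $W_1$ be their span. Choose a complement $W_0$ spanned by monomials, and let $\pi:W\to W_1$ be the projection along $W_0$. Put $\Theta_F(\tau)=\pi\mathcal L(F\circ\gamma_\tau)$. Then $\Theta_P(0)=0$, and the differential of $\Theta_P$ at 0 is the isomorphism
$$\tau\mapsto\tau_*\partial_xP+\sum_i\tau_ix^i\partial_yP.$$

The operator $\mathcal L$ involves only derivatives of order $a+b<\alpha\le N$. So $\Theta_F$ is $C^1$, and $\Theta_F-\Theta_P=O(\delta)$ in $C^1(\{|\tau|\le1\})$. The contraction mapping principle, applied to $\tau\mapsto\tau-d\Theta_P(0)^{-1}\Theta_F(\tau)$, gives b).

For a), suppose $R\in W_0$ and $P+R=P\circ\gamma_\tau+\text{const}$. Dilating gives $P+R_r=P\circ\gamma_{\tau(r)}+\text{const}$, where $\tau(r)$ has entries $r^{-1}\tau_*$ and $r^{i-m}\tau_i$. Since $R_r\in W_0$, we have $\Theta_P(\tau(r))=0$. But $\tau(r)\to0$ as $r\to\infty$, and $\Theta_P$ is injective near 0. Hence $\tau=0$ and $R=0$. ∎

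## 5. The Main Argument

**Theorem 5.1.** *If $(P,m)$ is a model, then $P$ is stable at the origin.*

**Proof.** Say that a model $(P',m')$ *precedes* $(P,m)$ if $\xi'<\xi$, or if $\xi'=\xi$ and $m'>m$. Only finitely many pairs $(\xi,m)$ occur, so by induction we may assume the theorem for all models preceding $(P,m)$.

**The case $\alpha>N$.**

From $a_1+mb_1=\alpha\le h(1+m)$ we get
$$\alpha\le h\,\frac{b_1-a_1}{b_1-h}.$$
The right side decreases in $b_1$, because $a_1<h$. If $a_1\ge1$, it follows that
$$\alpha\le h\,\frac{k-1}{k-h}=\nu-\frac h{k-h}<\nu-1.$$
If $b_1\ge k+1$, then $2h\ge b_1\ge3$, and
$$\alpha\le h\,\frac{k+1}{k+1-h}=\nu-\frac{h^2}{(k-h)(k+1-h)}\le\nu-\frac{h^2}2<\nu-1.$$
Both contradict $\alpha>N$, so $(a_1,b_1)=(0,k)$ and $N<mk\le\nu$. Thus neither $mk$ nor $m$ is an integer, and $P$ has no term of degree $0$ or $k-1$ in $y$. Since $P$ has at least two terms, Lemma 2.4 applies.

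From now on we assume $\alpha\le N$, and we take $W_0$ from Lemma 4.3.

**Stability of the nontrivial deformations.**

We claim that
$$P+R\text{ is stable at every }z\in\mathbb R^2,\text{ for each }R\in W_0\setminus\{0\}.\tag{5.1}$$
Let $Q=(P+R)(z+\cdot)-(P+R)(z)$. By Lemma 4.3a), this is a nontrivial element of $P+W$. If its order at the origin is at most $h$, Lemma 2.3 applies.

Otherwise its order is at least $k$. By Lemma 4.2, each frame for $Q$ has $\xi'\le\xi\le h$. So Lemma 3.3 gives a frame whose pair $(P',m')$ has $\mu'\le h$. If $\xi'=h$, then Lemma 4.2 forces $\xi=\mu=h$, and hence $p=1$. Thus $(P',m')$ is a model. By Lemma 4.2 it precedes $(P,m)$, so $P'$ is stable at the origin. By (F3) and (S1), so is $Q$. This proves (5.1).

**The decomposition.**

Let $\Omega_t=\{|x|<t,\ |y|<t^m\}$. Suppose $F=P+f$ with $\|f\|_{C^N(\mathbb R^2)}\le\delta$, and let $\phi$ be supported in $\Omega_{1/2}$. Change variables by the map $\gamma_\tau$ of Lemma 4.3b), and absorb the constant term of the phase into a translation of $G$. For small $\delta$ we are reduced to the situation where $\phi$ is supported in $\Omega_1$, $\|\phi\|_{C^j}\le1$, and
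$$F=P+R+E,\qquad R\in W_0,\qquad\|R\|_{C^N(\Omega_3)}+\|E\|_{C^N(\Omega_3)}\le C\delta.$$
Here $\partial_x^a\partial_y^bE(0,0)=0$ whenever $a+mb<\alpha$. We have
$$\|E_r\|_{C^N(\Omega_t)}\le C_t\delta\qquad\text{if }0<r\le1\text{ and }rt\le3.\tag{5.2}$$
To see this, note that the dilation multiplies $\partial_x^a\partial_y^bE$ by $r^{a+mb-\alpha}$. This factor is at most 1 when $a+b=N$, because $N\ge\alpha$. It is also at most 1 for each derivative that is nonzero at the origin. So (5.2) follows from Taylor's theorem.

For $R=\sum c_{ab}x^ay^b\in W$, define
$$[R]=\max_{a,b}|c_{ab}|^{1/(\alpha-a-mb)},$$
so that $[R_r]=[R]/r$. Let $\rho=[R]$. Note that $\rho\to0$ uniformly as $\delta\to0$.

Fix $\chi\in C_c^\infty(\Omega_2)$ with $\chi=1$ on $\Omega_1$. Let $\chi^r(x,y)=\chi(x/r,y/r^m)$ and $\zeta=\chi-\chi^{1/2}$. The support of $\zeta$ is a compact subset of $\Omega_3$ not containing the origin. By Lemma 2.3, $P$ is both $(\frac1\mu,0)$-stable and $(j,0)$-stable at each point of this support. Let $\delta_1>0$ be small enough for both of the resulting estimates in (S3), with $V=\Omega_3$.

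Fix $A\ge1$ such that $[R']\le1/A$ implies $\|R'\|_{C^N(\Omega_3)}\le\delta_1/2$ for $R'\in W$. These choices do not depend on $\delta$. We now take $\delta$ so small that $5A\rho\le1$ and $C_3\delta\le\delta_1/2$, where $C_3$ is the constant of (5.2).

If $\rho>0$, let $r_0$ be the power of 2 in $[A\rho,2A\rho)$. With $r$ running over powers of 2, we have on $\Omega_1$
$$1=\chi^{r_0}+\sum_{r_0<r\le1}(\chi^r-\chi^{r/2}).\tag{5.3}$$
If $\rho=0$, put $r_0=0$ and omit the first term. Then (5.3) holds away from the origin. In either case we use it to split $\int G(\lambda F)\phi$ into a central term $I_*$ and annular terms $I_r$.

**The analysis of the central term.**

Rescaling by $\rho$ gives
$$I_*=\rho^{1+m}\int G\big(\lambda\rho^\alpha(P+R_\rho+E_\rho)\big)\,\chi^{r_0/\rho}(x,y)\,\phi(\rho x,\rho^my)\,dx\,dy.$$
The amplitude is supported in $\bar\Omega_{4A}$ and has bounded $C^j$ norm. The polynomial $P+R_\rho$ belongs to the compact set
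$$\mathcal F=\{P+R':R'\in W_0,\ [R']=1\}.$$
By (5.1), we may apply (S3) to $\mathcal F$ with $K=\bar\Omega_{4A}$ and $V=\Omega_{5A}$. By (5.2), $E_\rho$ is an allowed perturbation once $\delta$ is small enough. Since $\rho\le1$ and $j\alpha\le1+m$, we obtain
$$|I_*|\le C\rho^{1+m-j\alpha}\lambda^{-j}(\ln(2+\lambda\rho^\alpha))^p\le C\lambda^{-j}(\ln(2+\lambda))^p.\tag{5.4}$$

**The analysis of the annular terms.**

For $r_0<r\le1$ we have
$$I_r=r^{1+m}\int G\big(\lambda r^\alpha(P+R_r+E_r)\big)\,\zeta(x,y)\,\phi(rx,r^my)\,dx\,dy.$$
Since $[R_r]\le1/A$, our choices give $\|R_r+E_r\|_{C^N(\Omega_3)}\le\delta_1$.

The amplitude is the sum of the smooth function $\phi(0,0)\zeta$ and a function of $C^j$ norm $O(r^j)$. To the first we apply the $(\frac1\mu,0)$ estimate or the trivial bound, whichever is better. To the second we apply the $(j,0)$ estimate. With $\kappa=1+m-j\alpha=j(h-\xi)\ge0$, this yields
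$$|I_r|\le C\lambda^{-j}r^\kappa\Big(\min\big((\lambda r^\alpha)^j,(\lambda r^\alpha)^{j-1/\mu}\big)+r^j\Big).\tag{5.5}$$

The terms $r^j$ have a bounded sum, and the minimum is at most 1 because $\mu\le h$. We sum (5.5) over $r$ in three cases.

- If $\xi<h$, then $\kappa>0$, and the sum is $O(\lambda^{-j})$.
- If $\mu<h$, the minimum decays geometrically on both sides of $r=\lambda^{-1/\alpha}$, and the sum is again $O(\lambda^{-j})$.
- If $\xi=\mu=h$, then $p=1$. The terms with $\lambda r^\alpha\le1$ sum to $O(\lambda^{-j})$, and there are $O(\ln(2+\lambda))$ other terms, each $O(\lambda^{-j})$.

In each case $\sum_r|I_r|\le C\lambda^{-j}(\ln(2+\lambda))^p$. Together with (5.4), this shows that $P$ is stable at the origin. ∎

**Proof of Theorems 1.1 and 1.5.** By Theorem 3.4, either Lemma 2.3 applies to $S$, or $S$ has a frame giving a model. In the second case we use Theorem 5.1, (F3) and (S1). Either way $S$ is stable at the origin.

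Let $U$ be the neighborhood in Definition 2.1, and let $D$ be any disk centered at the origin with $\bar D\subset U$. There is a bounded extension operator from $C^N(\bar D)$ to $C^N(\mathbb R^2)$. So if $\|f\|_{C^N(\bar D)}$ is small enough, then after extending $f$ we have (2.1) with $(s,q)=(j,p)$ and $F=S+f$.

Taking $G(t)=e^{it}$ gives Theorem 1.5. For Theorem 1.1, take $G$ to be the indicator function of $(-1,1)$, $\lambda=1/\epsilon$, and a fixed nonnegative $\phi\in C_c^\infty(U)$ equal to 1 on $D$. ∎
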